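\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\kk{\mathbf{k}}
\def\P{\mathbb{P}}
\def\Aut{{\sf{Aut}}}
\def\GL{{\sf{GL}}}
\def\SL{{\sf{SL}}}
\def\rk{{\sf{rk}}}
\def\g{{\mathfrak{g}}}
\def\sll{{\mathfrak{sl}}}
\def\MM{{\mathcal{M}}}
\def\OO{{\mathcal{O}}}
\def\WW{{\mathcal{W}}}
\def\TT{{\mathcal{T}}}
\def\eps{\varepsilon}
\def\Zex{Z_{\mathrm{ex}}}

\begin{document}

\title[Holomorphic actions without the K\"ahler hypothesis]
{Holomorphic actions, Hopf manifolds, and Kummer examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

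\begin{abstract}
Let a lattice of an almost simple real Lie group of rank $\geq n-1$ act
holomorphically on a compact complex manifold $M$ of dimension $n\geq 3$. We prove
that, up to finite index, the action factors through the identity component of the
automorphism group or is a Kummer example. Cantat and Zeghib obtained this
alternative for K\"ahler manifolds; here no assumption is made on $M$. Hopf manifolds
are the only non-K\"ahler manifolds on which such a lattice acts with infinite image.

\vspace{0.1cm}

\noindent{\sc R\'esum\'e.} Nous \'etendons \`a toutes les vari\'et\'es complexes
compactes de dimension $n\geq 3$ le th\'eor\`eme de Cantat et Zeghib sur les actions
holomorphes des r\'eseaux de rang au moins $n-1$. Les seuls exemples non
k\"ahl\'eriens sont des vari\'et\'es de Hopf.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Zimmer Program}
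Let $G$ be an {\bf almost simple} real Lie group: it is connected, its center is
finite, and its Lie algebra $\g$ is simple. Assume that its real rank $\rk_\R(G)$ is
at least $2$, and let $\Gamma\subset G$ be a lattice. Zimmer's program asks for a
description of the actions of $\Gamma$ on compact manifolds of small dimension. Brown,
Fisher and Hurtado proved that smooth actions have finite image in dimension less than
$\rk_\R(G)$ (see \cite{BFH1,BFH2}). Tori and their blow-ups first appear in dimension
$\rk_\R(G)+1$. For lattices of $\SL_n(\R)$ and manifolds of real dimension $n$, Fisher
and Melnick proposed a conjectural list of all actions \cite{FM}; see \cite{BL,BRW3}
for results on smooth actions, and the recent work of Rodriguez Hertz and Wang
\cite{RW1} for real analytic ones.

This article solves the corresponding problem for holomorphic actions in complex
dimension $n=\rk_\R(G)+1$. The real dimension is then $2n$, outside the range of those
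classifications.

\subsection{Automorphisms}
The group $\Aut(M)$ of holomorphic diffeomorphisms of a compact complex manifold $M$ is
a complex Lie group. We denote by $\Aut(M)^0$ its identity component, and we say that
a property holds {\bf virtually} if it holds for a subgroup of finite index.

When $M$ is K\"ahler, a theorem of Fujiki and Lieberman shows that a group which is not
virtually contained in $\Aut(M)^0$ has infinite image in the cohomology of $M$. This is
the starting point of Cantat \cite{Ca} and of Cantat and Zeghib \cite{CZ}, who then
use the K\"ahler cone, the Hodge index theorem and Yau's theorem. None of these tools
is available on a general complex manifold, and new examples occur. If $\Delta$ is an
infinite discrete subgroup of $\C^*$, the {\bf Hopf manifold}
\[
(\C^n\setminus\{0\})/\Delta
\]
is compact, is not K\"ahler, and carries an action of $\SL_n(\C)$. In this text, the
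name refers only to these quotients by homotheties.

\subsection{Rigidity and Kummer examples}
The group $\SL_n(\Z)$ acts on the $n$-th power of an elliptic curve, and this action
is not virtually contained in a connected group of automorphisms. Quotients and
blow-ups lead to the following notion (see \cite{CZ}).

\begin{defi}
An action of a group on $M$ is a {\bf Kummer example} if there are equivariant maps
$M\to M_0\leftarrow T$, where $M_0$ is an orbifold, the first map is a birational
morphism, and the second is a finite orbifold cover by a complex torus on which the
group acts by automorphisms.
\end{defi}

\begin{mainthm}
Let $\Gamma$ be a lattice in an almost simple real Lie group $G$, let $M$ be a
connected compact complex manifold of dimension $n\geq 3$, and let
$\rho\colon\Gamma\to\Aut(M)$ be a morphism with infinite image. Then
$\rk_\R(G)\leq n$.
\begin{itemize}
\item[(1)] If $\rk_\R(G)=n$, then $M\simeq\P^n(\C)$ and $\g$ is $\sll_{n+1}(\R)$ or
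$\sll_{n+1}(\C)$.
\item[(2)] If $\rk_\R(G)=n-1$, a finite index subgroup $\Gamma_0\subset\Gamma$
satisfies one of the following.

{\rm (2-a)} $\rho(\Gamma_0)\subset\Aut(M)^0$.

{\rm (2-b)} $\g$ is $\sll_n(\R)$ or $\sll_n(\C)$, and the action of $\Gamma_0$ is a
Kummer example. More precisely, $M$ is the blow-up at finitely many points of the
quotient of a torus by a finite cyclic group of homotheties.
\end{itemize}
\end{mainthm}

This is the Main Theorem of \cite{CZ} with the K\"ahler hypothesis removed. Its
content lies in assertion (2), from which the rest follows. Combined with the lists of
examples given in \cite{CZ}, it has the following consequence.

\begin{maincor}
In the Main Theorem, assume that $\rk_\R(G)\geq n-1$. Then $M$ is projective or is a
Hopf manifold. If $\Gamma$ is cocompact, $\rho(\Gamma)$ is virtually contained in
$\Aut(M)^0$.
\end{maincor}

The alternative (2) fails in dimension $\rk_\R(G)+2$, as the product of a Kummer
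example with a curve of genus $2$ shows. For groups other than $\SL_n(\R)$ and
$\SL_n(\C)$, Kummer examples only occur in dimensions larger than $\rk_\R(G)+1$; we do
not study those dimensions.

\subsection{Strategy of the proof and complements}
Hodge theory is replaced by the study of measures on the suspension
$(G\times M)/\Gamma$ that are invariant under the solvable group $AN$ of an Iwasawa
decomposition (\S\ref{S:prelim}). In \S\ref{S:hyp} we contract the copies of
$\P^{n-1}(\C)$ with negative normal bundle, and get an orbifold $M_0$.

Suppose that such a measure, on the suspension of $M_0$, is not $G$-invariant. In
\S\ref{S:second} we construct a second action of the root groups, which does preserve
it. The difference between the two actions turns out to be holomorphic. In
\S\ref{S:hopf} it produces a flag manifold, a copy of $\P^{n-1}(\C)$ with non-negative
normal bundle, or a Hopf manifold. Each case gives (2-a).

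Otherwise all these measures are $G$-invariant. In \S\ref{S:tori} we linearize the
action along one of them, and identify an open subset of $M_0$ with an open subset of
a torus quotient. If this subset had a boundary, the boundary would carry another
measure with non-zero exponents, and the identification would extend across it. This
gives (2-b). Section \ref{S:end} deduces the remaining statements.

\subsection{Sources of the method}
The ergodic theory of the suspension comes from \cite{NZ,BRW1,BRW2,BFH1,BFH2}. The
homogeneity argument of \S\ref{par:leaf} goes back to Katok and Spatzier \cite{KS};
related arguments for lattice actions, with Lyapunov manifolds of real dimension one,
appear in \cite{ABZ,BRW3}. Gaining regularity one root group at a time is an idea of
Margulis \cite{Ma}. Lemma \ref{lem:lin} is a measurable version of a theorem of Cairns
and Ghys \cite{CG}. Building a torus from the symmetries of a linearizing chart follows
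Katok and Rodriguez Hertz \cite{KR}; see also \cite{BL}, and \cite{RW2} for homogeneous
structures on open subsets when an ergodic volume is preserved. The contraction in
\S\ref{S:hyp} and the lifting to the torus follow \cite{CZ}.

\section{Suspension, Lyapunov exponents, superrigidity}\label{S:prelim}

Until Section \ref{S:end} we assume $\rk_\R(G)=n-1\geq 2$. We write $\gamma$ for
$\rho(\gamma)$, and $\kk$ stands for $\R$ or $\C$. When $\g\simeq\sll_n(\kk)$, we
replace $G$ by its universal cover, whose center is finite, and $\Gamma$ by its
preimage.

\subsection{Suspension}
Fix an Iwasawa decomposition $G=KAN$. Let $P=Z_K(A)AN$, and let $N^-$ be opposite to
$N$. By a {\bf root} we mean an indivisible restricted root $\beta$; the root group
$U^\beta$ has Lie algebra $\g_\beta\oplus\g_{2\beta}$. In type $A_{n-1}$ the roots are
denoted $\eps_i-\eps_j$, with $\sum\eps_i=0$.

The group $G$ acts on the {\bf suspension} $X=(G\times M)/\Gamma$. The projection
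$p\colon X\to G/\Gamma$ is equivariant, and $G$ acts by biholomorphisms between its
fibers; $M_x$ denotes the fiber through $x$. Derivatives and Lyapunov exponents are
always taken along the fibers. We trivialize $p$ over the fundamental domain of
\cite[\S2]{BRW2} and fix a hermitian metric on $M$. Then $g\in G$ acts on the fiber
over $b$ by an element of $\Gamma$ whose word length is an integrable function of $b$,
locally uniformly in $g$.

Let $\MM$ be the compact convex set of probability measures on $X$ that project to the
Haar measure. Let $f$ be a measurable function on $X$, dominated by an integrable
function on the base. Since the marginal is fixed, $\mu\mapsto\int f\,d\mu$ is
continuous (resp.\ lower semi-continuous) on $\MM$ as soon as $f$ is so on each fiber.
In particular, the average top exponent of $a\in A$ is an upper semi-continuous
function of the $a$-invariant measure $\mu\in\MM$.

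We call $\mu\in\MM$ {\bf admissible} if it is $AN$-invariant and $A$-ergodic. By
Moore's theorem, the ergodic components of an $A$-invariant measure $\mu\in\MM$ belong
to $\MM$. By Mautner's lemma, they are invariant under every one-parameter group which
is generated by a root vector and preserves $\mu$.

\begin{thm}[Brown, Fisher, Hurtado]\label{thm:BFH}
If $\rho(\Gamma)$ is not virtually contained in $\Aut(M)^0$, some $A$-invariant measure
in $\MM$ has a non-zero exponent.
\end{thm}

Indeed, otherwise derivatives grow subexponentially \cite[Theorem D]{BFH2}, so that
$\Gamma$ preserves a riemannian metric (\cite[Theorem 2.4]{BFH1} and \cite{dlS}). Then
$\rho(\Gamma)$ is relatively compact in the Lie group $\Aut(M)$.

\subsection{Lyapunov manifolds and entropy}
Let $\mu\in\MM$ be $A$-invariant and ergodic. Its exponents, counted with complex
multiplicities, are $n$ linear forms on $A$. For a linear form $\lambda\neq0$, let
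$E^\lambda_x$ be the sum of the Oseledets spaces with exponent in $\R_{>0}\lambda$. It
is tangent to the coarse Lyapunov manifold $W^\lambda(x)\subset M_x$, an injectively
immersed complex manifold. The stable manifold of $a\in A$ in $M_x$ is denoted
$W^s_a(x)$. We use the following results of Brown, Rodriguez Hertz and Wang (see
\cite{BRW1}, and \cite[Proposition 5.1]{BRW2} for the last one).
\begin{itemize}
\item[(a)] For a root $\beta$, the coarse Lyapunov manifold in $X$ is
$\WW^\beta(x)=U^\beta W^\beta(x)$. If $x$ and $y\in uW^\beta(x)$ are typical, with
$u\in U^\beta$, then $W^\beta(y)=uW^\beta(x)$. The same holds for $W^s_a$ and the
unipotent group contracted by $a$.
\item[(b)] If $\beta(a)>0$, the entropies along these manifolds satisfy
\[
h(a\,|\,\WW^\beta)=h(a\,|\,W^\beta)
+\log\det\big(\mathrm{Ad}(a)|_{\mathrm{Lie}(U^\beta)}\big).
\]
\item[(c)] The entropy $h^F(a)=h^F(a^{-1})$ relative to $G/\Gamma$ is the sum of the
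$h(a\,|\,W^\lambda)$ over the half-lines $\R_{>0}\lambda$ with $\lambda(a)>0$. If it
vanishes, a conull set meets each $W^s_a(x)$ in at most one point.
\item[(d)] If $E^\beta=0$ for a root $\beta$, then $\mu$ is $U^\beta$-invariant.
\end{itemize}
When $\dim_\C E^\lambda=1$, the curve $W^\lambda(x)$ is an increasing union of disks
whose conformal radii at $x$ tend to infinity. Hence there is a unique biholomorphism
\[
\phi^\lambda_x\colon E^\lambda_x\to W^\lambda(x)
\]
mapping $0$ to $x$ and tangent to the identity. It satisfies
$a\circ\phi_x^\lambda=\phi^\lambda_{ax}\circ Da$.

The next lemma is a variant of a lemma of An, Brown and Zhang \cite[\S3]{ABZ}.

\begin{lem}\label{lem:av}
Let $Y\subset M$ be compact and $\Gamma$-invariant. Assume that the suspension of $Y$
carries a measure of $\MM$ which is invariant under some $a\in A$ and has a positive
top exponent. Then it carries an admissible measure with a non-zero exponent.
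\end{lem}

\begin{proof}
Choose connected normal subgroups $\{1\}=N_0\subset\dots\subset N_r=N$ of $AN$, with
$N_{j+1}=V_jN_j$ for one-parameter groups $V_j$ generated by root vectors. We construct
$AN_j$-invariant, $A$-ergodic measures with a non-zero exponent. For $j=0$, average
along $A$ and take an ergodic component.

Let $\mu$ be the measure at step $j$. Its exponents do not all lie on a line.
Otherwise, by (d), $\mu$ would be invariant under the groups $U^\alpha$ with $\alpha$
off that line; these generate $G$, so the line would be invariant under the Weyl
group, which is absurd. Thus some $a\in A$ commuting with $V_j$ has a positive
exponent. Average $\mu$ along $V_j$ and then along $A$. By semi-continuity the top
exponent of $a$ remains positive, and a suitable ergodic component completes step
$j+1$.
\end{proof}

\subsection{Superrigidity}
Let $\Gamma$ act ergodically on a probability space $\Sigma$, preserving the measure.

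\begin{thm}[Zimmer; see {\cite[Theorem 1.4]{FMa}}]\label{thm:Z}
Every integrable cocycle over this action, with values in a real algebraic group, is
cohomologous to $\pi(\gamma)c(\gamma,s)$, where $\pi$ is a continuous morphism defined
on a finite cover of $G$ and $c$ takes values in a compact group centralizing the
image of $\pi$.
\end{thm}

The reference assumes $G$ algebraic. To allow a finite center, one first reduces the
cocycle to the centralizer of the finite group representing the central elements that
act trivially on $\Sigma$, and then divides by the center.

\begin{lem}\label{lem:eq}
Let $H\subset G$ be a closed subgroup containing a non-trivial unipotent one-parameter
group. Then $\Gamma$ is ergodic on $\Sigma\times G/H$. If $W$ is a finite dimensional
representation of $G$, every measurable equivariant map $f$ from $\Sigma\times G/H$ to
$W$ or to $\P(W)$ has the form $f(s,gH)=gw$, with $w$ fixed by $H$.
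\end{lem}

\begin{proof}
By Moore's theorem, the unipotent group is ergodic on the probability space
$\Gamma\backslash(\Sigma\times G)$; this gives the first assertion. The map
$g^{-1}f(s,gH)$ is defined on this space and is $H$-equivariant. A recurrent point of a
unipotent flow on $W$ or $\P(W)$ is fixed. So this map is invariant under the flow,
hence constant.
\end{proof}

\subsection{Separate analyticity}
We say that a measurable map is {\bf analytic} on an open set if it agrees there almost
everywhere with a real analytic map. Recall that pluripolar subsets of $\C^k$ meet
$\R^k$ in sets of Lebesgue measure zero.

\begin{lem}\label{lem:cross}
Let $f\colon\R^k\times\R^l\to M$ be measurable, and analytic on almost every slice
$\{s\}\times\R^l$ and $\R^k\times\{t\}$. Then $f$ is analytic in a neighborhood of
almost every point.
\end{lem}

\begin{proof}
Let $f_s$ and $f^t$ be the analytic maps on the slices. Take polydisks $D\subset\C^k$
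and $D'\subset\C^l$ with rational real centers and radii, and a coordinate ball $V$ in
a countable atlas of $M$. Let $C$ be the set of real points $s\in D$ such that $f_s$
extends to a holomorphic map $D'\to V$, and define $C'\subset D'$ symmetrically. The
products $C\times C'$ cover almost every point.

By Lusin's theorem, we may replace $C$ and $C'$ by countably many compact subsets,
each equal to the support of its Lebesgue measure, on which the extensions depend
continuously on the parameter. Then $f_s(t)=f^t(s)$ on $C\times C'$, and we get a
separately holomorphic map on $(C\times D')\cup(D\times C')$. The cross theorem
\cite[Chapter 5]{JP} extends it holomorphically near every pair of locally
pluriregular points, hence to a box around almost every point of $C\times C'$. Apply
the identity principle first to the maps $f_s$, $s\in C$, and then to the maps $f^t$:
the extension agrees with $f$ almost everywhere on the real points of the box.
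\end{proof}

\section{Projective hypersurfaces and their contraction}\label{S:hyp}

Let $Z\subset M$ be a smooth hypersurface isomorphic to $\P^{n-1}(\C)$, with normal
bundle $\OO(k)$. We call it {\bf exceptional} if $k<0$.

\subsection{Non-negative normal bundles}

\begin{lem}\label{lem:big}
If $k\geq0$ and the class of $Z$ in $H^2(M,\Z)$ has a finite $\Gamma$-orbit, then
$\rho(\Gamma)$ is virtually contained in $\Aut(M)^0$.
\end{lem}

\begin{proof}
Since $H^1(Z,\OO(jk))=0$, the maps $H^1(M,\OO((j-1)Z))\to H^1(M,\OO(jZ))$ are onto,
hence bijective for large $j$. For such $j$, every section of $\OO(jZ)$ on $Z$ extends
to $M$. If $k>0$, this shows that $Z$ is big.

If $k=0$, we get a holomorphic map $f\colon M\to\P^1(\C)$ having $jZ$ as a fiber. By
adjunction $-K_M$ is ample on $Z$, so some multiple $-lK_M$ is relatively very ample
near this fiber. The coherent sheaf $f_*\OO(-lK_M)$ becomes globally generated after a
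twist. Hence $-lK_M+l'Z$ is big for a suitable large $l'$.

In both cases $M$ is Moishezon and $\Gamma$ virtually fixes a big class. By a theorem
of Jia and Meng \cite{JM}, $\Aut(M)^0$ has finite index in the stabilizer of such a
class.
\end{proof}

\subsection{The orbifold $M_0$}
Two distinct exceptional hypersurfaces $Z$ and $Z'$ are disjoint. Otherwise, as
$n\geq3$, their intersection would contain a curve $C$; we would have $Z'\cdot C>0$
because $Z'$ cuts an effective non-zero divisor on $Z$, and $Z'\cdot C<0$ because
$C\subset Z'$. Intersecting with lines, we see that the classes of the exceptional
hypersurfaces are linearly independent. So there are finitely many of them; let $\Zex$
be their union.

For $j\geq1$, the groups $H^1(Z,\OO(j))$ and $H^1(Z,TZ\otimes\OO(j))$ vanish. By
Grauert's criterion \cite[\S4]{Gr}, a neighborhood of an exceptional $Z$ is isomorphic
to a neighborhood of the zero section of $\OO(k)$. Contracting the components of
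$\Zex$ to points, we get an equivariant morphism $M\to M_0$. Near each contracted
point, $M_0$ is the quotient of $(\C^n,0)$ by a finite, possibly trivial, group of
homotheties.

Define $X_0$ and $\MM_0$ from $M_0$ as before, using an orbifold metric. An
$A$-invariant ergodic measure of $\MM_0$ may be carried by the suspension of the
contracted points, which is a finite cover of $G/\Gamma$; it is then $G$-invariant by
Moore's theorem. Otherwise it comes from a measure on $X$ with the same exponents.
Thus Lemma \ref{lem:av} holds for $M_0$, with the same proof.

\begin{thm}\label{thm:stiff}
If $\rho(\Gamma)$ is not virtually contained in $\Aut(M)^0$, every $AN$-invariant
measure in $\MM_0$ is $G$-invariant.
\end{thm}

The proof occupies the next two sections.

\section{Non-invariant measures and a second action}\label{S:second}

In this section, $\mu$ is an admissible measure on $X$ which is not $G$-invariant.

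\subsection{Missing roots}\label{par:missing}
Let $S\subset G$ be the stabilizer of $\mu$. A root $\beta$ is {\bf missing} if
$U^\beta\not\subset S$; such a root is negative. The closed group $S\cap U^\beta$ is
normalized by $A$, so it is connected and generated by root vectors. If it were
non-trivial, then $S$, which contains $U^{-\beta}$, would contain a representative of
the reflection in $\beta$, and therefore $U^\beta$. Thus $S\cap U^\beta=\{1\}$ when
$\beta$ is missing.

It follows that the missing roots are those lying outside the proper parabolic
subalgebra $\mathrm{Lie}(S)+\mathrm{Lie}(P)$. There are at least $n-1$ of them, with
equality only in type $A_{n-1}$, for the maximal parabolic attached to an end of the
Dynkin diagram (see \cite[\S1]{BRW2}). By (d), each of them is positively proportional
to an exponent. Two cases remain.
\begin{itemize}
\item[(F)] There are $n$ missing roots, and they account for all the exponents.
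\item[(P)] The type is $A_{n-1}$ and, up to the symmetry of the diagram, the missing
roots are $\beta_j=\eps_j-\eps_1$, $2\leq j\leq n$. There is one more exponent $\chi$.
\end{itemize}
In case (P), $S$ contains representatives of the permutations of
$\eps_2,\dots,\eps_n$, so the list of exponents is invariant under them. Hence the
$E^{\beta_j}$ have the same dimension, which must be $1$, and $\chi\in\R\eps_1$. In both
cases, if $\beta$ is missing, then $\dim_\C E^\beta=1$ and no other non-zero exponent
is proportional to $\beta$.

In case (F), choose an ergodic element of $A$ that contracts $N^-$ (see \cite{PS}). All
its exponents are negative. By \cite[Theorem II]{RuW}, the conditional measures of
$\mu$ on the fibers have a constant finite number of atoms, which carry all the mass.

\begin{lem}\label{lem:erg}
If $\beta$ is missing, the subgroup $\ker\beta\subset A$ is ergodic.
\end{lem}

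\begin{proof}
In case (F), $\ker\beta$ is ergodic on $G/\Gamma$, so it has finitely many ergodic
components on $X$; the connected group $A$ preserves each of them. In case (P),
Mautner's lemma shows that a $\ker\beta$-invariant function is invariant under the
groups $U^{\eps_i-\eps_j}$ with $i,j\geq2$, hence under $\ker\eps_1$, and therefore
under $A$.
\end{proof}

\subsection{Leafwise measures}\label{par:leaf}
Fix a missing root $\beta$ and drop it from the notation. We parametrize $\WW(x)$ by
\[
U\times E_x\to\WW(x),\qquad (u,z)\mapsto u\phi_x(z).
\]
The conditional measures of $\mu$ along $\WW$ give a Radon measure $m_x$ on
$U\times E_x$, defined up to a constant. Automorphisms of $\C$ are affine; so, by (a),
the parametrizations based at two typical points $y=u\phi_x(z)$ and $x$ differ by a map
\begin{equation}\label{eq:change}
\tau_{u,z,\kappa}(u',z')=(u'u,\,z+\kappa z'),
\end{equation}
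and this map sends $m_y$ to a multiple of $m_x$.

\begin{pro}\label{pro:graph}
For almost every $x$, $m_x$ is a Haar measure on the graph of an injective continuous
morphism $\ell_x\colon U\to E_x$.
\end{pro}

\begin{proof}
By Lemma \ref{lem:erg} and \cite{PS}, there is an ergodic element $t\in\ker\beta$ at
which the exponents outside $\R\beta$ do not vanish. Let $X_1$ be the set of points
whose forward $t$-orbit equidistributes towards $\mu$. Since $t$ commutes with $U$, the
points of $uX_1$ equidistribute towards $u\mu$. Thus
\begin{equation}\label{eq:disj}
uX_1\cap X_1=\emptyset\qquad\text{for all }u\in U\setminus\{1\}.
\end{equation}
Fix $a\in A$ with $\beta(a)>0$, and a measurable partition $\zeta$ subordinate to $\WW$
such that the partitions $a^{-j}\zeta$ increase to the partition into points.

\smallskip
\noindent{Step 1.---} \emph{The fiber $\{1\}\times E_x$ is $m_x$-negligible.}
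Otherwise, by ergodicity, $q(x)=\mu_x^\zeta(W(x))$ is positive almost everywhere. The
martingale theorem, applied in each atom of $\zeta$, gives
$q(a^jx)=\mu_x^{a^{-j}\zeta}(W(x))\to1$. So $q=1$ almost everywhere, and
$h(a\,|\,\WW)=h(a\,|\,W)$. This contradicts (b).

\smallskip
\noindent{Step 2.---} \emph{The bundle $E$ has a measurable $t$-invariant hermitian
norm.} Choose $x$ with law $\mu$, then $y=u\phi_x(z)$ with law $\mu_x^\zeta$. The point
$y$ has law $\mu$, and $u\neq1$ almost surely by Step 1. Let $\eta>0$. Choose a compact
set $C\subset U\setminus\{1\}$ and $R>0$ such that $u\in C$ and $|z|\leq R$ with
probability at least $1-\eta$. Choose a compact set $X_2\subset X_1$ of measure at
least $1-\eta$ on which $\phi_x$ depends continuously on $x$. By \eqref{eq:disj} and
compactness, there is $\delta>0$ such that $u'\phi_{x'}(z')\notin X_2$ whenever
$u'\in C$, $x'\in X_2$ and $|z'|<\delta$.

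For each $j\in\Z$ we have $t^jy=u\phi_{t^jx}(Dt^jz)$, and both $t^jx$ and $t^jy$ lie in
$X_2$ with probability at least $1-2\eta$. Hence $\Vert Dt^j|_{E_x}\Vert\geq\delta/R$ on
a set of measure at least $1-3\eta$. The same estimate for $-j$ gives an upper bound.
So the laws of the functions $\log\Vert Dt^j|_E\Vert$ form a tight family, and this
cocycle is a coboundary by a theorem of Moore and Schmidt \cite{MS}.

\smallskip
\noindent{Step 3.---} \emph{The measure $m_x$ is a Haar measure on a closed connected
subgroup of $U\times E_x$.} Identify $E_x$ isometrically with $\C$. The class of $m_x$
modulo constants and rotations of $\C$ is $t$-invariant, hence constant. We can thus
choose the identifications so that all $m_x$ are proportional to one measure $m$. The
invariant norm is unique up to a constant, so $Da$ multiplies it by a constant, which
is larger than $1$. Consequently the half-line $\R_{>0}m$ is preserved by a contracting
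automorphism
\[
\theta(u,z)=(a^{-1}ua,\,cz),\qquad |c|<1.
\]
By \eqref{eq:change}, for $m$-almost every $(u,z)$ it is also preserved by some
$\tau_{u,z,\kappa}$. It is then preserved by
$\tau_{1,0,\kappa}=\lim\theta^j\tau_{u,z,\kappa}\theta^{-j}$, and so by the right
translation $\tau_{u,z,1}$.

The right translations preserving $\R_{>0}m$ therefore form a closed subgroup
$L\subset U\times\C$ of full measure. It is $\theta$-invariant, hence connected. The
character by which $L$ multiplies $m$ is $\theta$-invariant, hence trivial. So $m$ is a
Haar measure on $L$.

\smallskip
\noindent{Step 4.---} \emph{The group $L$ projects onto $U$, and injectively to $\C$.}
The leafwise measures along $\WW$ and $W$ are Haar measures on $L$ and $L\cap\C$. So
$h(a\,|\,\WW)$ and $h(a\,|\,W)$ are the logarithms of the jacobians of $\theta^{-1}$ on
these two groups. By (b), $a$ has the same jacobian on the projection of $L$ as on $U$;
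thus the projection is onto. If $(u,0)\in L$, then left multiplication by $u$ preserves
$m$, so $uX_1$ meets $X_1$ and $u=1$.

\smallskip
\noindent{Step 5.---} \emph{The intersection $L\cap\C$ is trivial.} Suppose not. By
Step 4, $\dim_\R U=1$ and $L$ is the graph of a non-zero $\R$-linear map $\C\to U$.
Moreover $h(a\,|\,W)>0$. Applying (c) to an element that expands $N^-$ and to its
inverse, we see that we are in case (P) with $\chi\neq0$. So all exponents of $t$ on
$TM/E$ are non-zero.

The groups $U^{\pm\beta}$ generate a group locally isomorphic to $\SL_2(\R)$. Let
$u_s\in U$ and $v\in U^{-\beta}$ correspond to
$\left(\begin{smallmatrix}1&0\\ s&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&1\\ 0&1\end{smallmatrix}\right)$. The element $v$ preserves
$\mu$ and commutes with $t$. The germs at $x$ of $W(x)$ and $v^{-1}W(vx)$ coincide.
Indeed, the leading term of their difference would be a non-zero $t$-invariant section
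of some bundle $(E^*)^{\otimes j}\otimes(TM/E)$; such a bundle has no zero exponent, so
this is excluded by Poincar\'e recurrence.

By \eqref{eq:disj}, we may define a function $f$ by $f=s$ on $u_sX_1$. On almost every
curve $W(x)$, it agrees Lebesgue almost everywhere with a non-zero $\R$-linear function
of the coordinate $z$; in particular it is harmonic. For small $s$ we have
$vu_s\in u_{s/(1+s)}AN$, hence $vu_s\mu=u_{s/(1+s)}\mu$ and $f\circ v=f/(1+f)$. Thus $f$
and $f/(1+f)$ are both harmonic on $W(x)$ near $x$. This is impossible, because the
laplacian of $f/(1+f)$ is $-2(1+f)^{-3}|\nabla f|^2$.
\end{proof}

In particular, the missing roots do not contribute to $h^F$. As $\chi$ cannot
contribute to both $h^F(a)$ and $h^F(a^{-1})$, we get
\begin{equation}\label{eq:zero}
h^F(a)=0\qquad\text{for all }a\in A.
\end{equation}

\subsection{The second action}
For $u\in U^\beta$, put
\[
u\star x=u\,\phi^\beta_x(\ell_x(u))\ \text{ if $\beta$ is missing},\qquad
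u\star x=ux\ \text{ otherwise}.
\]
When $\beta$ is missing, $u\star x$ is the unique point of the support of $m_x$ with
first coordinate $u$. By \eqref{eq:change}, this defines an action of $U^\beta$ on a
conull set. It preserves $\mu$, because the leafwise measures along its orbits are Haar
measures. For $a\in A$, we have almost everywhere
\begin{equation}\label{eq:star}
p(u\star x)=u\,p(x),\qquad a(u\star x)=(aua^{-1})\star(ax).
\end{equation}

\begin{lem}\label{lem:action}
These actions extend to a measure preserving action $\star$ of $N^-$. In case
{\rm(P)}, $\g\simeq\sll_n(\kk)$ and they extend to a measure preserving action of $G$.
\end{lem}

\begin{proof}
Let $N'$ be a conjugate of $N$ under the Weyl group, and let $a\in A$ contract it. Let
$w$ be a word in the root groups of $N'$, with value $\bar w\in N'$. By (a) and
induction on the length, $w\star x\in\bar wW^s_a(x)$ almost everywhere. If $\bar w=1$,
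then (c) and \eqref{eq:zero} give $w\star x=x$. We obtain a morphism from $N'$ to the
Polish group of automorphisms of $(X,\mu)$. It is continuous, since $N'$ is the product
of its root groups.

In case (P), the root spaces have dimension at most $2$ by Proposition
\ref{pro:graph}, so $\g\simeq\sll_n(\kk)$. Each Steinberg relation takes place in one of
the groups $N'$. Hence the Steinberg group $\mathrm{St}_n(\kk)$ acts, and the associated
Steinberg symbol is continuous. A continuous symbol is trivial on $\C$; on $\R$ it is
trivial unless both arguments are negative \cite[\S9 and Appendix]{Mi}. So the action
factors through the universal cover $G$ of $\SL_n(\kk)$. It is continuous because a
product of root groups maps submersively onto a neighborhood of the identity. By
Mackey's theorem, these continuous morphisms come from Borel actions.
\end{proof}

For $g\in N^-$, and for $g\in G$ in case (P), we compare the two actions by setting
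\[
\psi_x(g)=g(g^{-1}\star x)\in M_x.
\]
The definition and \eqref{eq:star} give, almost everywhere,
\begin{equation}\label{eq:psi}
\psi_x(gg')=g\,\psi_{g^{-1}\star x}(g'),\qquad \psi_{ax}(aga^{-1})=a\,\psi_x(g).
\end{equation}
By the first formula and Fubini's theorem, a local property which holds for almost
every $x$ at almost every $g$ also holds for almost every $x$ at $g=1$, and conversely.
On a root group, $\psi_x$ is constant or equal to $\phi^\beta_x\circ(-\ell_x)$; so it is
analytic there.

\begin{lem}\label{lem:entire}
For almost every $x$, the map $\psi_x$ agrees almost everywhere on $N^-$ with a
holomorphic map from the complexification $N^-_\C$ to $M_x$. This map sends $1$ to $x$,
and restricts to $\phi^\beta_x\circ(-\ell_x)$ on each missing root group.
\end{lem}

\begin{proof}
Choose a series $N_{j+1}=N_jV_j$ in $N^-$ as in the proof of Lemma \ref{lem:av}, and
assume that the first assertion holds for $N_j$. For $u\in N_j$ and $v\in V_j$,
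\[
\psi_x(uv)=u\,\psi_{u^{-1}\star x}(v)=v\,\psi_{v^{-1}\star x}(v^{-1}uv).
\]
So Lemma \ref{lem:cross} applies: $\psi_x$ is analytic near almost every point of
$N_{j+1}$, hence near $1$ for almost every $x$. Let $a\in A$ contract $N^-$. By
recurrence, there is a complex neighborhood $B$ of $1$ to which $\psi_{a^ix}$ extends
for infinitely many $i>0$. By \eqref{eq:psi}, $\psi_x$ extends to the sets
$a^{-i}Ba^i$, and these exhaust the complexification of $N_{j+1}$. The second assertion
follows from Fubini's theorem.
\end{proof}

\section{Flag manifolds, hypersurfaces and Hopf manifolds}\label{S:hopf}

We now prove Theorem \ref{thm:stiff}. Assume that $\rho(\Gamma)$ is not virtually
contained in $\Aut(M)^0$. If the theorem fails, there is an admissible measure $\mu$ on
$X$ which is not $G$-invariant and does not charge the suspension of $\Zex$. We derive
a contradiction in each of the cases (F) and (P).

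\subsection{Flag manifolds}
Consider case (F). The measures $c\mu$, $c\in Z_K(A)$, are ergodic for an element of
$A$ whose exponents are all negative. The basin of each of them contains an open subset
of almost every fiber, and distinct measures have disjoint basins. So these measures
are countably many, hence finitely many because $Z_K(A)$ is compact. Their sum is
$P$-invariant. Its atoms in the fibers define a measurable $\Gamma$-equivariant map
$\Phi$ from $G/P$ to the finite subsets of $M$.

Let $G_\C$ be the adjoint group of $\g\otimes\C$ and let $Y=G_\C/P_\C$. Apply Lemma
\ref{lem:entire} to the measures $c\mu$. For almost every $g\in G$, we get a finite set
$\mathcal F_g$ of holomorphic maps from the cell $gN^-_\C P_\C/P_\C$ to $M$ such that
$\Phi(\xi)=\{f(\xi)\,|\,f\in\mathcal F_g\}$ for almost every real point $\xi$. An
element of $\mathcal F_g$ agrees with some element of $\mathcal F_{g'}$ on a set of real
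points of positive measure, hence on the intersection of the two cells. These cells
cover $Y$, because conull subsets of $G$ are Zariski dense.

So the elements of $\mathcal F_g$ extend to $Y$ and form a finite set which is
independent of $g$. It is permuted by $f\mapsto\gamma f\gamma^{-1}$. Thus there is a
holomorphic map $f\colon Y\to M$ which is equivariant under a finite index subgroup. It
is onto, since the image of its differential at a typical real point contains the $n$
lines $E^\beta$. By Borel's density theorem, the algebraic equivalence relation
$f(y)=f(y')$ is $G_\C$-invariant. Hence $M$ is a homogeneous space of the connected
group $G_\C$, through which $\Gamma$ virtually acts. This is a contradiction.

\subsection{Maps from $\C^n$ to $M$}\label{par:maps}
From now on we are in case (P). The group $G$ acts on $\kk^n$, with basis
$(e_1,\dots,e_n)$. The stabilizer $H$ of $e_1$ is connected, because
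$\kk^n\setminus\{0\}$ is simply connected, and is generated by the non-missing root
groups. So the two actions of $H$ coincide, and $\psi_x$ descends to a measurable map
$\kk^n\setminus\{0\}\to M_x$. Formula \eqref{eq:psi} becomes
\begin{equation}\label{eq:psi2}
\psi_{g\star x}=g\circ\psi_x\circ g^{-1},\qquad
\psi_{ax}=a\circ\psi_x\circ\bar a^{-1},\quad\text{where }\bar a=e^{-\eps_1(a)}a.
\end{equation}
Let $\widehat G=G\times\R_{>0}$ act linearly on $\C^n$, and on $X$ through $G$. By
\eqref{eq:psi2}, \emph{the law of the random map $\psi_x$ is invariant under
conjugation by $\widehat G$.}

Since $N^-e_1=\{z_1=1\}$, Lemma \ref{lem:entire} shows that $\psi_x$ is analytic on
almost every affine hyperplane and on almost every affine line. By Lemma
\ref{lem:cross}, applied in generic linear coordinates, it is analytic near almost
every point, hence near $e_1$.

Suppose that $\kk=\C$. The conformal structure and the orientation induced by $\ell_x$
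on $U^{\beta_2}$ are $\ker\beta_2$-invariant, hence constant. They are preserved by the
unitary diagonal matrices of $H$, which rotate $U^{\beta_2}$. So $\ell_x$ is linear or
antilinear over $\C$. Conjugating the identification $G=\SL_n(\C)$ if necessary, we
assume that it is linear. Then $\psi_x$ is holomorphic on almost every complex line.

Thus, for both fields, $\psi_x$ defines a germ of holomorphic map
$(\C^n,e_1)\to(M_x,x)$. Take $a\in A$ with
$\bar a=\mathrm{diag}(1,\frac12,\dots,\frac12)$. By recurrence and \eqref{eq:psi2}, as
in Lemma \ref{lem:entire}, $\psi_x$ extends holomorphically to a {\bf slab}
$\{z\in\C^n\,|\,\,|z_1-1|<\delta\}$. The same holds with $z_1$ replaced by almost any
linear form $\xi$ defined over $\kk$. The intersection of two slabs is convex, and
meets $\kk^n$ if it is not empty. So these extensions agree, and $\psi_x$ is
holomorphic on a dense open subset of $\C^n$.

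The differential $D\psi_x(e_1)$ maps $\C e_j$ onto $E_x^{\beta_j}$ for $j\geq2$, and the
vector $D\psi_x(e_1)e_1$ is $A$-invariant. Either this vector vanishes almost
everywhere, or it has exponent zero and $\psi_x$ is a local biholomorphism at $e_1$.

\subsection{Hypersurfaces}\label{par:hyp}
Assume that the vector vanishes. By invariance, the radial derivative of $\psi_x$
vanishes on all slabs. The maps $[z]\mapsto\psi_x(z/\xi(z))$, for two independent forms
$\xi$ and $\xi'$, then agree near $\{\xi=\xi'=1\}$. So they define a holomorphic map
$\Psi_x\colon\P^{n-1}(\C)\to M_x$.

The restriction of $\psi_x$ to $\{z_1=1\}$ is an injective immersion near $e_1$, hence
everywhere by recurrence. The same is true on almost every hyperplane, so $\Psi_x$ is
an embedding. Its image $Z_x$ contains $x$, and is therefore not exceptional. The law of
$Z_x$ is $G$-invariant. It induces a $\Gamma$-invariant probability measure on the
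countable set $H^2(M,\Z)$, whose atoms have finite orbits. Lemma \ref{lem:big} gives a
contradiction.

\subsection{Hopf manifolds}
Thus $\psi_x$ is a local biholomorphism at $e_1$. Let $\Omega_x$ be the largest open
subset of $\C^n\setminus\{0\}$ to which it extends as a local biholomorphism with values
outside $\Zex$. By recurrence, $\Omega_x$ contains a slab around almost every affine
hyperplane defined over $\kk$. We shall prove that $\Omega_x=\C^n\setminus\{0\}$.

In this paragraph, a {\bf projection} is a map $\varpi(z)=\xi(z)v$, where the vector $v$
and the linear form $\xi$ are defined over $\kk$ and $\xi(v)=1$. Linear maps act
diagonally on $(\C^n)^d$.

\begin{lem}\label{lem:rec}
Let $V\subset(\C^n)^d$ be open and $\widehat G$-invariant, and let $R$ be a random closed
subset of $V$ with $\widehat G$-invariant law. Almost surely,
$\varpi(R)\cap V\subset R$ for every projection $\varpi$.
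\end{lem}

\begin{proof}
The map $g=\varpi+\frac12(\mathrm{Id}-\varpi)$ comes from $\widehat G$, and
$g^j\to\varpi$. By Poincar\'e recurrence in the compact metrizable space of closed
subsets of $V$, almost surely $g^jR\to R$ along a subsequence. This proves the inclusion
for a countable dense set of projections. Since $R$ is closed, it holds for all of them.
\end{proof}

Apply this lemma to the complement $R$ of $\Omega_x$ in $\C^n\setminus\{0\}$. If $R$
contains a point of $\lambda\kk^n$, with $\lambda\in\C^*$, then it contains
$\lambda\kk^n\setminus\{0\}$. Since $e_1\notin R$, the set $R$ is empty when $\kk=\C$.
When $\kk=\R$, a vector with independent real and imaginary parts has a non-zero real
image under some projection, so it is not in $R$. Hence
\[
R=I\cdot(\R^n\setminus\{0\})
\]
for a closed proper subset $I=-I$ of the unit circle. By \eqref{eq:psi2}, $I$ is an
$A$-invariant function of $x$. So $\Omega_x$ is a set $\Omega$ which does not depend on
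$x$, and its complement has real codimension at least $2$.

Let $\mu'$ be a second measure with the same properties as $\mu$ and the same missing
roots. Let $\psi'$ and $\Omega'$ be the corresponding random map and domain.

\begin{lem}\label{lem:uniq}
For every $\widehat G$-invariant joint law of $(\psi,\psi')$, the following holds almost
surely. If $\psi(z)=\psi'(z')$ and $(\varpi_0z,\varpi_0z')\in\Omega\times\Omega'$ for some
projection $\varpi_0$, there is a homothety $\lambda$ such that $z'=\lambda z$,
$\Omega'=\lambda\Omega$ and $\psi=\psi'\circ\lambda$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:rec} to the set $R\subset\Omega\times\Omega'$ of pairs with the same
image. It contains $(\varpi_0z,\varpi_0z')$, which we write $(w,\lambda w)$. Near this
point, $R$ is the graph of a biholomorphism $h$. For $\varpi$ close to $\varpi_0$ we get
\[
h(\varpi w)=\lambda\varpi w,\qquad h(\varpi z)=\varpi z'.
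\]
The points $\varpi w$ fill a set with non-empty interior in a complex multiple of
$\kk^n$. So $h$ is the homothety $\lambda$, and the second equality gives
$z'=\lambda z$. The maps $\psi$ and $\psi'\circ\lambda$ agree on the connected dense set
$\Omega\cap\lambda^{-1}\Omega'$, and their domains coincide by maximality.
\end{proof}

\begin{lem}
The set $\Omega$ is equal to $\C^n\setminus\{0\}$.
\end{lem}

\begin{proof}
Otherwise $\kk=\R$, and there are unit complex numbers $\lambda_j\notin I$ converging to
a point of $I$. Let $\mu_j\in\MM_0$ be the law of the point $\psi_x(\lambda_je_1)$. By
\eqref{eq:psi2}, it is invariant under $A$ and $H$, and the derivative cocycle of
$a\in A$ over $\mu_j$ is measurably conjugate to $\bar a$ (after lifting it to
$(X,\mu)$). We may assume that $\mu_j$ converges to $\mu_\infty\in\MM_0$. Then
\[
\int\log|\det Da|\,d\mu_\infty=\log\det\bar a=-n\eps_1(a).
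\]
For a $G$-invariant measure this integral vanishes, since it defines a morphism
$G\to\R$. So a positive proportion of the ergodic components of $\mu_\infty$ are not
$G$-invariant. They are admissible and $H$-invariant, and they do not charge the
contracted points. Choose one of them, $\mu'$, whose conditional measures on the fibers
are carried by the supports of those of $\mu_\infty$. By \S\ref{par:maps} and
\S\ref{par:hyp}, it has a random local biholomorphism $\psi'$, with domain $\Omega'$.

Choose $\delta<1/2$ such that $\Omega'$ contains the ball $B(e_1,2\delta)$. For
$y\in X_0$, let $f(y)$ be the conditional probability, given that the base point is
$p(y)$, that $y\in\psi'(B(e_1,\delta))$. This function is lower semi-continuous on the
fibers, and $\int f\,d\mu_\infty>0$ by the choice of $\mu'$. So $\int f\,d\mu_j>0$ for
large $j$.

Take $\psi$ and $\psi'$ over the same point of $G/\Gamma$, and conditionally independent
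given this point. This joint law is $\widehat G$-invariant. For large $j$, with positive
probability, $\psi(\lambda_je_1)=\psi'(z')$ for some $z'\in B(e_1,\delta)$. Lemma
\ref{lem:uniq}, with $\varpi_0(z)=z_1e_1$, shows that $\Omega$ contains
$B(\lambda_je_1,\delta/2)$. This contradicts the choice of the $\lambda_j$.
\end{proof}

Now apply Lemma \ref{lem:uniq} with $\psi'=\psi$. The fibers of $\psi$ are the orbits of
the discrete group $\Delta=\{\lambda\in\C^*\,|\,\psi\circ\lambda=\psi\}$. The volumes of
the sets $\psi(\{2^j\leq|z|<2^{j+1}\})$ form a stationary sequence of positive random
variables, so their sum is almost surely infinite. If $\Delta$ were finite, this sum
would be at most $|\Delta|\,\mathrm{vol}(M)$. Hence $\Delta$ is infinite, and $\psi$
identifies the compact manifold $(\C^n\setminus\{0\})/\Delta$ with $M$.

An automorphism of this Hopf manifold lifts to $\C^n\setminus\{0\}$ and extends to $\C^n$
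by Hartogs' theorem. The lift normalizes $\Delta$; comparing derivatives at the origin,
it commutes with $\Delta$, and so it is linear. Thus $\Aut(M)=\GL_n(\C)/\Delta$ is
connected. This last contradiction proves Theorem \ref{thm:stiff}.

\section{Invariant measures, flat charts and tori}\label{S:tori}

We still assume that $\rho(\Gamma)$ is not virtually contained in $\Aut(M)^0$, and we
prove (2-b).

\subsection{Hyperbolic measures}\label{par:hypm}
Let $\nu$ be an ergodic $\Gamma$-invariant probability measure on $M_0$. We call it
{\bf hyperbolic} if the representation $\pi$ given by Theorem \ref{thm:Z} for the
derivative cocycle is not trivial. Equivalently, the suspension of $\nu$ has a non-zero
exponent.

Such a measure exists. Theorem \ref{thm:BFH} and Lemma \ref{lem:av} give an admissible
measure on $X$ with a non-zero exponent. Its image in $X_0$ still has one. Indeed, the
norm of $\gamma$ on the tangent and normal bundles of $\Zex$ is bounded by a power of
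the norms of $D\gamma^{\pm1}$ at the contracted points. By Theorem \ref{thm:stiff}, this
image is the suspension of a $\Gamma$-invariant measure.

Let $\nu$ be any hyperbolic measure. Since $G$ has rank $n-1$ and acts non-trivially on
$V=\C^n$, we have $\g\simeq\sll_n(\kk)$, and we may choose this isomorphism so that $\pi$
is the standard representation (see \cite[\S6.1]{CZ}). The centralizer of $\pi$ consists
of scalars. So we get measurable frames $V\to T_mM_0$, defined up to scalars of modulus
$1$, in which $D\gamma$ is $\pi(\gamma)$. Lemma \ref{lem:eq}, applied with $H=G$ to an
ergodic component of this circle bundle, shows:
\begin{itemize}
\item[$(*)$] \emph{in these frames, every measurable $\Gamma$-invariant tensor field is
fixed by $G$.}
\end{itemize}

\begin{lem}\label{lem:lin}
There is a measurable family of holomorphic germs $\phi_m\colon(T_mM_0,0)\to(M_0,m)$,
tangent to the identity, such that $\gamma\circ\phi_m=\phi_{\gamma m}\circ D\gamma$ for
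$\nu$-almost every $m$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:Z} to the action on $j$-jets of holomorphic charts. The resulting
cocycle takes values in a reductive subgroup of the jet group, and such a subgroup is
conjugate into the Levi factor $\GL_n(\C)$. This gives the $j$-jet of $\phi_m$. It is
unique by $(*)$, since $\mathrm{Sym}^i(V^*)\otimes V$ has no non-zero fixed vector for
$i\geq2$. So $\phi_m$ exists as a formal series.

In the suspension, the exponents are $\eps_1,\dots,\eps_n$. Compose the uniformization
$\phi_x^{\eps_1}$ of $W^{\eps_1}(x)$ with the inverse of this series. For $j\geq2$, the
term of degree $j$ of the result is an $A$-invariant section of a bundle with exponents
$\eps_i-j\eps_1\neq0$; so it vanishes. Hence the series converges on $E^{\eps_1}_x$. For
$x=[g,m]$, this line is $\pi(g)^{-1}\C e_1$ in the frame at $m$.

Write the series as $\sum P_j$ in local coordinates, with $P_j$ homogeneous of degree
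$j$. For almost every $m$, we have shown that $\sup_j|P_j(v)|^{1/j}$ is finite for almost
every $v\in\kk^n$. It is thus bounded on a compact set which is not pluripolar. The
Bernstein--Walsh inequality gives $\Vert P_j\Vert\leq C^j$, and the series converges.

If $\nu$ is carried by singular points, one works in uniformizing charts. The germs of
$\Gamma$ lift up to a finite group of homotheties, with which they commute. The jet
group is replaced by the centralizer of this finite group, divided by it, and
$\phi_x^{\eps_1}$ by the Koenigs linearization of a local stable curve. The rest of the
argument is unchanged.
\end{proof}

Composing with the frames, we obtain a space $\Sigma$ of germs
$\phi\colon(\C^n,0)\to M_0$. The group $\Gamma$ acts on it by
$\phi\mapsto\gamma\circ\phi\circ\pi(\gamma)^{-1}$, and preserves an ergodic probability
measure for which $\phi(0)$ has law $\nu$.

A map to $M_0$ is {\bf\'etale} if it is locally a uniformizing chart. Let $a\in A$
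contract $\{z_1=0\}$. By recurrence in the suspension of $\Sigma$, for almost every
$(g,\phi)$ there is a ball $B$ around $0$ such that $\phi$ has an \'etale extension to
$\pi(a^jg)^{-1}B$ for infinitely many $j>0$. These convex sets contain $0$, so the
extensions agree. Their union contains almost every linear hyperplane defined over
$\kk$; since $n\geq3$, it has full Lebesgue measure. From now on, $\phi$ is extended to
the largest open set $\Omega(\phi)\subset\C^n$ on which it is \'etale.

\subsection{Invariant volume}

\begin{lem}\label{lem:vol}
Every $\Gamma$-invariant subset $Y\subset M_0$ of positive volume carries an absolutely
continuous invariant probability measure.
\end{lem}

\begin{proof}
Let $\omega\in\MM_0$ be the product of the Haar measure and of the normalized volume of
$Y$. If the lemma fails, the unitary representation of $G$ on half-densities of the
suspension of $Y$ has no invariant vector. Let $\tau$ be a smooth, symmetric,
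bi-$K$-invariant probability measure on $G$ whose support is a compact neighborhood of
$1$. By property (T), it acts with norm $c<1$. So
$\iint|\det Dg|\,d\omega\,d\tau^{*j}(g)\leq c^j$. By Jensen's inequality and the chain
rule,
\[
\iint\log|\det Dg|\,d\omega_j\,d\tau(g)\leq\log c<0,\qquad\text{where }
\omega_j=\frac1j\sum_{i=0}^{j-1}\tau^{*i}*\omega.
\]
A limit point of $(\omega_j)$ in $\MM_0$ is $\tau$-stationary and satisfies the same
inequality. By Furstenberg's theorem, it is the average over $K$ of a unique
$P$-invariant measure \cite[Theorem 1.4]{NZ}. By uniqueness on $G/\Gamma$, the latter
belongs to $\MM_0$, so it is $G$-invariant by Theorem \ref{thm:stiff}. But the integral
vanishes for a $G$-invariant measure.
\end{proof}

\subsection{Flat charts}
The group $G$ has a conull open orbit in $\C^n$, and the stabilizers contain unipotent
one-parameter groups. By Lemma \ref{lem:eq}, $\Gamma$ is ergodic on $\Sigma\times\C^n$.
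The map $(\phi,v)\mapsto\phi(v)$ is equivariant, and the image of the measure class is
absolutely continuous. By Lemma \ref{lem:vol}, this image class contains an ergodic
invariant probability measure $\nu_1$.

Apply Theorem \ref{thm:Z} to $\nu_1$. We get a representation $\pi_1$ and a field of
frames; let $\sigma$ be this field modulo scalars.

\begin{pro}\label{pro:flat}
The representation $\pi_1$ is equivalent to $\pi$. If $\sigma$ is normalized so that
$\pi_1=\pi$, then almost every $\phi\in\Sigma$ satisfies:
\begin{enumerate}
\item $\phi^*\nu_1$ is a positive multiple of the Lebesgue measure;
\item $D\phi(v)$ represents $\sigma(\phi(v))$ for almost every $v$.
\end{enumerate}
\end{pro}

\begin{proof}
The density of $\phi^*\nu_1$ is an invariant function on $\Sigma\times\C^n$, whence (1).
If $\pi_1$ were trivial, there would be a measurable invariant hermitian metric. By
Lemma \ref{lem:eq}, its pull-back at $v$ would be invariant under the stabilizer of $v$,
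which is not compact. So $\nu_1$ is hyperbolic.

Consider the projective isomorphism $J=D\phi(v)^{-1}\circ\sigma(\phi(v))$. By Lemma
\ref{lem:eq}, it depends only on $v$, and
\[
J(\pi(g)v)=\pi(g)\,J(v)\,\pi_1(g)^{-1}\qquad(g\in G).
\]
So $J$ is analytic on the open orbit, and $\sigma$ is analytic on an invariant open set
of full $\nu_1$-measure. Now $\sigma$ is a section of the holomorphic bundle of
projective frames, and $\Gamma$ changes it by constant matrices acting on the right.
Thus $(\bar\partial\sigma)\sigma^{-1}$ is an invariant section of
$\overline{T^*M_0}\otimes\sll(TM_0)$. It vanishes by $(*)$, because the adjoint
representation is irreducible of dimension $n^2-1>n$. Hence $J$ is holomorphic.

It follows, for $\kk=\R$ as well as for $\kk=\C$, that $J$ is equivariant under the Lie
algebra $\sll_n(\C)$. So $J(v)$ intertwines the restrictions of $\pi_1$ and $\pi$ to the
perfect Lie algebra $\mathfrak h_v=\{Y\in\sll_n(\C)\,|\,Yv=0\}$. Thus $\pi_1$ is
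$\C$-linear and has a non-zero $\mathfrak h_v$-fixed vector. As $n\geq3$, this excludes
the dual representation, and $\pi_1\simeq\pi$. Finally, only scalars commute with
$\mathfrak h_v$, so $J(v)$ is the identity.
\end{proof}

A {\bf flat chart} is an \'etale map $\phi\colon\Omega(\phi)\to M_0$ satisfying (1) and
(2), whose domain contains almost every linear hyperplane defined over $\kk$ and is
maximal. If $\phi$ is a flat chart, so is $\gamma\circ\phi\circ\pi(\gamma)^{-1}$.

\begin{lem}\label{lem:trans}
If two flat charts satisfy $\phi'(z')=\phi(z)$, there is a map $h(v)=\lambda v+b$, with
$\lambda\in\C^*$, such that $h(z')=z$, $h(\Omega(\phi'))=\Omega(\phi)$ and
$\phi'=\phi\circ h$. In particular, $\phi$ and $\phi'$ have the same image.
\end{lem}

\begin{proof}
Near $z'$ we have $\phi'=\phi\circ h$ for a germ of biholomorphism $h$. By (2), $Dh$ is
scalar at every point; since $n\geq2$, this forces $h(v)=\lambda v+b$. By maximality, it
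remains to prove that $\Omega(\phi')\cap h^{-1}\Omega(\phi)$ is connected.

Let $c=h^{-1}(0)$. If $c=0$, this set contains almost every linear hyperplane defined
over $\kk$, and their union is connected and dense. If $c\neq0$, it contains the affine
subspaces $\{\xi=0\}\cap\{\xi'=\xi'(c)\}$, for independent forms $\xi$ and $\xi'$ in a
conull subset of $(\kk^n)^*$. Their union is dense. It is connected: one passes from
one pair $(\xi,\xi')$ to another by changing one form at a time, through generic forms,
and three hyperplanes with independent equations always meet.
\end{proof}

\subsection{The torus}
Fix a flat chart $\phi$, with domain $\Omega$ and image $O$. Let $\Delta$ be the group of
maps $h(v)=\lambda v+b$ such that $\phi\circ h=\phi$. By (1), it consists of euclidean
isometries, and it is discrete because $\phi$ is \'etale. By Lemma \ref{lem:trans},
$\phi$ induces an isomorphism $\Omega/\Delta\to O$. Since $\Omega$ is conull and $\nu_1$
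is finite, $\Delta$ has finite covolume. By Bieberbach's theorem, its translations form a
lattice $\Lambda$, and $F=\Delta/\Lambda$ is a finite cyclic group of homotheties of the
torus $T=\C^n/\Lambda$.

The sets $\gamma O$ are equal or disjoint and have the same positive measure, so the
stabilizer of $O$ has finite index. By Lemma \ref{lem:trans}, each of its elements
$\gamma$ lifts through $\phi$ to affine maps, whose linear parts are multiples of
$\pi(\gamma)$. These maps normalize $\Delta$, hence act on $T$; they form an extension of
the stabilizer by $F$. Those that act trivially on $\Lambda/3\Lambda$ form a finite index
subgroup which meets $F$ trivially. So a finite index subgroup of $\Gamma$ lifts to $T$,
with linear parts $\lambda_\gamma\pi(\gamma)$. By property (T), the character
$\gamma\mapsto\lambda_\gamma$ has finite image.

Replacing $\Gamma$ by a finite index subgroup, we may therefore assume that $\Gamma$
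preserves $O$ and acts on $T$ with linear part $\pi$. We replace $\nu_1$ by its
normalized restriction to $O$. This is the image of the Haar measure of $T$, so it is
still ergodic. The next statement completes the proof of (2-b).

\begin{pro}
The open set $O$ is equal to $M_0$, and $M_0\simeq T/F$.
\end{pro}

\begin{proof}
Let $C$ be the complement of $\Omega/\Lambda$ in $T$. If $C$ is empty, then $O$ is
compact and we are done. Assume that it is not empty. The group $G\ltimes\C^n$ acts on
the suspension $\TT$ of $T$, with $\C^n$ translating the fibers. Let $\TT_C\subset\TT$ be
the suspension of $C$.

Let $j$ be the largest integer such that $\TT_C$ carries a probability measure $\mu$
which projects to the Haar measure and is invariant under
$A\ltimes(\C e_1+\dots+\C e_j)$. The value $j=0$ is possible because $A$ is amenable, and
$j<n$ because $C\neq T$. Put $e=e_{j+1}$. With positive probability, the line $x+\C e$
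is not contained in $\TT_C$; otherwise, averaging $\mu$ along $\C e$ and then along $A$
would increase $j$. Let $\mu'$ be the convolution of $\mu$ with a gaussian measure on
$\C e$. For every $\delta>0$, the set
\[
\TT_\delta=\big\{x\in\TT\ \big|\ 0<\inf\{|z|\,:\,x+ze\in\TT_C\}<\delta\big\}
\]
then has positive $\mu'$-measure.

Choose $a\neq1$ in $\ker\eps_{j+1}$. It commutes with translations along $e$, so it
preserves $\mu'$ and $\TT_\delta$. By Moore's theorem, the normalized restriction of
$\mu'$ to $\TT_\delta$ projects to the Haar measure. Its image under $\phi$ is an
$a$-invariant measure $\mu_\delta\in\MM_0$, with top exponent $\max_i\eps_i(a)>0$. Since
$\Omega/\Lambda\to O$ is proper, a given compact subset of the suspension of $O$ has
$\mu_\delta$-measure zero for small $\delta$. A limit point as $\delta\to0$ is thus
carried by the suspension of the boundary $\partial O$. By semi-continuity, its top
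exponent is positive.

By Lemma \ref{lem:av} and Theorem \ref{thm:stiff}, $\partial O$ carries a hyperbolic
measure. Apply \S\ref{par:hypm} and Proposition \ref{pro:flat} to it. We obtain charts
$\phi'$ with $\phi'(0)\in\partial O$, and an absolutely continuous ergodic measure
$\nu_1'$. The image of $\phi'$ meets $O$, so $\nu_1'(O)>0$ and $\nu_1'=\nu_1$. We may
therefore use the same field $\sigma$ in Proposition \ref{pro:flat}, and $\phi'$ is a
flat chart. By Lemma \ref{lem:trans} its image is $O$, which contradicts
$\phi'(0)\in\partial O$.
\end{proof}

\section{Classification of the examples}\label{S:end}

Assertion (2) of the Main Theorem is now proved. We deduce the other statements from it
and from results of \cite{CZ} which hold for all compact complex manifolds.

\subsection{Connected groups of automorphisms}\label{par:conn}
Assume that $\rho(\Gamma)$ is infinite and virtually contained in $\Aut(M)^0$. By
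property (T) and the theorems of Margulis \cite{Ma}, $\Aut(M)^0$ contains an almost
simple complex Lie group $H$ whose Lie algebra is a simple factor of $\g\otimes\C$ (see
\cite{Ca} and \cite[\S3.2]{CZ}). Its rank is at least $\rk_\R(G)$, with equality only if
$\g$ is split or complex.

By \cite[\S3.1]{CZ}, the rank of $H$ is at most $n$, and equality implies that
$M\simeq\P^n(\C)$ and that $H$ has Lie algebra $\sll_{n+1}(\C)$. If the rank of $H$ is
$n-1$, then by \cite[\S3.4]{CZ} the manifold $M$ is one of the following: $\P^n(\C)$; a
quadric of dimension $3$ or $4$; the projectivization of a rank $2$ vector bundle over
$\P^{n-1}(\C)$; the product of $\P^{n-1}(\C)$ with a curve; a principal elliptic bundle
over $\P^{n-1}(\C)$.

\subsection{The rank bound and assertion (1)}
Suppose that $r=\rk_\R(G)\geq n$. Let $B$ be a curve of genus $2$, and let $\Gamma$ act on
$M'=M\times B^{r+1-n}$ through the first factor. Assertion (2) applies to $M'$. This
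action is not a Kummer example, because a torus does not dominate $B$. Since
$\Aut(M')^0=\Aut(M)^0$, we are in the situation of \S\ref{par:conn}. Hence $r=n$,
$M\simeq\P^n(\C)$, and $\g$ is $\sll_{n+1}(\R)$ or $\sll_{n+1}(\C)$.

\subsection{Proof of the Corollary}
In case (2-b), the classification of \cite[\S6]{CZ} shows that $T$ is an abelian variety
and that $\Gamma$ is not cocompact; so $M$ is projective.

In the other cases, $M$ is listed in \S\ref{par:conn}, and only the elliptic bundles may
fail to be projective. Principal $\C/\Lambda_0$-bundles over $\P^{n-1}(\C)$ are
classified by a class $c\in H^2(\P^{n-1}(\C),\Lambda_0)\simeq\Lambda_0$. If $c=0$, the
bundle is a product. Otherwise it is induced from the $\C^*$-bundle
$\C^n\setminus\{0\}\to\P^{n-1}(\C)$ by the surjective morphism
$\C^*\simeq\C/\Z\to\C/\Lambda_0$, $z\mapsto\pm cz$. Then $M$ is the Hopf manifold defined
by the kernel of this morphism. \qed

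\end{document}
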